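\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Mc}{\mathcal M}
\newcommand{\cf}{\mathfrak c}
\newcommand{\pf}{\mathfrak p}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pt}{P^{\rm top}_g}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\title[Criteria for Weyl asymptotics on graded Lie groups]{Necessary and sufficient conditions for Weyl asymptotics on graded Lie groups}
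\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P\geq0$ be a uniformly Rockland operator of order $m$ on a graded Lie group of homogeneous dimension $d$. For every $\gamma>0$, we determine exactly which functions $f$ give $M_f(1+P)^{-\gamma/m}$ singular values of Weyl order, and exactly which satisfy Weyl's formula. In the critical case $\gamma=d/2$, the answer is stated in terms of chains of dyadic cubes. It implies an $L\log L$ estimate asked for by Liu, McDonald, Sukochev and Zanin. It also describes all potentials $V\geq0$ on $\R^2$ for which the number of bound states of $-\Delta-\alpha V$ is $O(\alpha)$, or obeys Weyl's law. For $\gamma\leq m/2$, the results hold for divergence form operators with bounded measurable coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The asymptotic formula of Birman and Solomyak for operators of negative order \cite{BS77} was carried over to sub-Laplacians on stratified groups in \cite{MSZ}, and to uniformly Rockland operators on graded groups by Liu, McDonald, Sukochev and Zanin \cite{LMSZ}. These results concern a negative power of the operator multiplied by a weight $f$, and they impose sufficient conditions on $f$. Here we give necessary and sufficient conditions, for every negative power. We also allow measurable coefficients.

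\subsection{History of Weyl-type asymptotics}
Let $G$ be a graded Lie group of homogeneous dimension $d$, and let $P\geq0$ be a uniformly Rockland operator of order $m$ with smooth coefficients. For $\gamma>0$, put
\[
p=\frac d\gamma,\qquad T_f=M_f(1+P)^{-\gamma/m},\qquad w(g)=\frac{\tau(\exp(-\Pt))}{\Gamma(\frac dm+1)}.
\]
Here $M_f$ is multiplication by $f$, $\Pt$ is the top order part of $P$ frozen at $g$, and $\tau$ is the trace on the group von Neumann algebra. The main theorem of \cite{LMSZ} states that, for $f\in C_c^\infty(G)$, the singular values satisfy
\begin{equation}\label{weyl}
\lim_{k\to\infty}k^{1/p}\mu(k,T_f)=\Big(\int_G|f(g)|^pw(g)\,dg\Big)^{1/p}<\infty.
\end{equation}
It is extended there to $f\in L_p(G)$ when $p>2$, and to $f\in\ell_p(L_q)(G)$ with $q>2$ when $p\leq2$. The authors ask whether an Orlicz condition suffices when $p=2$. On $\R^d$ this is due to Solomyak \cite{So} for even $d$ and to Sukochev and Zanin \cite{SZ} in general. Liu and Zhang \cite{LZ} recently proved the analogue on quantum tori. For other recent Weyl laws, see \cite{FM,Po}.

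The Orlicz condition is not necessary, and the case $p=2$ contains a classical problem. Let $N(\alpha)$ be the number of negative eigenvalues of $-\Delta-\alpha V$ on $\R^2$, where $V\geq0$. The problem is to describe the potentials for which $N(\alpha)=O(\alpha)$ as $\alpha\to\infty$, and those for which $N(\alpha)\sim\frac\alpha{4\pi}\int V$. Birman and Laptev \cite{BL} showed that these classes differ. Laptev and Solomyak described both for radial $V$ \cite{LS12}, treated a class of non-radial perturbations, and recorded the general problem as open \cite{LS13}. Further estimates are in \cite{GN,Sh}. We know of no earlier complete description.

\subsection{Graded Lie groups}
We follow the conventions of \cite{LMSZ}. The dilations of $G$ are $\delta_t$, and the identity is $e$. We fix linearly independent right-invariant generators $X_j$ of the Lie algebra, homogeneous of degrees $v_j$, and let $v$ be the least common multiple of these degrees. For a word $\alpha$, the homogeneous degree of $X^\alpha$ is $\len\alpha$. Put
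\[
\Delta=-\sum_j(-1)^{v/v_j}X_j^{2v/v_j},\qquad\Lambda=(-\Delta)^{1/2v},\qquad J=(1-\Delta)^{1/2v}.
\]
The Sobolev space $W^t$ has norm $\|J^tu\|_2$. The space $C_b^\infty$ consists of the functions $a$ with every $X^\alpha a$ bounded.

Fix a right-invariant homogeneous metric $\rho$ \cite{HS}, with balls $B(g,r)$, and write $B=B(e,1)$. Haar measure is denoted by $|\cdot|$. Fix also a system of dyadic cubes $\Dc=\bigcup_{j\geq0}\Dc_j$. This means that each $\Dc_j$ is a Borel partition of $G$, refined by $\Dc_{j+1}$, and that
\[
B(z_Q,c_0\ell(Q))\subset Q\subset B(z_Q,C_0\ell(Q)),\qquad\ell(Q)=\theta^j,\quad Q\in\Dc_j,
\]
for some points $z_Q$ and constants $0<\theta<1$, $c_0,C_0>0$. We require that $|Q'|\leq|Q|/4$ for every child $Q'$ of $Q$. Such systems exist by \cite[Theorem 2.2]{HK}, where the last property is obtained by omitting generations. On $\R^2$ one may take the usual dyadic squares of side at most $1$.

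\subsection{Differential operators}
Let $m$ be a positive integer and let $s=m/2$.

\begin{definition}\label{def-P}
A \emph{coercive operator of order $m$} is the self-adjoint operator $P$ associated with a non-negative form
\[
\pf[u,u']=\sum_{\len\alpha+\len\beta\leq m}\langle a_{\alpha\beta}X^\beta u,X^\alpha u'\rangle,\qquad u,u'\in W^s,
\]
such that $\pf[u,u]+\|u\|_2^2\geq c\|u\|_{W^s}^2$ for some $c>0$. We assume that $a_{\alpha\beta}\in L_\infty(G)$ if $\len\alpha,\len\beta\leq s$, and that $a_{\alpha\beta}\in C_b^\infty$ otherwise.
\end{definition}

The brackets denote the duality of Sobolev spaces where necessary. The operator $\Pt$ is associated with the sum of the terms with $\len\alpha+\len\beta=m$, with coefficients frozen at $g$. By Lemma \ref{rescale} below, it is defined for almost every $g$, and $w$ is bounded above and away from zero. We use the condition
\begin{equation}\label{D}
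\operatorname{dom}\big((1+P)^{\gamma/m}\big)=W^\gamma.\tag{D}
\end{equation}
The operators of \cite{LMSZ} are coercive and satisfy \eqref{D} for all $\gamma>0$; see \cite[Appendix C]{LMSZ}. By interpolation, every coercive operator satisfies \eqref{D} for $\gamma\leq m/2$. This covers the Birman--Schwinger exponent $\gamma=m/2$ for divergence form operators with bounded measurable coefficients.

\subsection{Main results}
Under \eqref{D}, the operator $T_f$ can only be bounded if $f$ is locally square integrable, and we assume this throughout. Put
\[
\sigma(E)=\int_E|f|^2,\qquad b(Q)=\ell(Q)^{2\gamma-d}\sigma(Q).
\]
We call $\sigma(E)$ the \emph{mass} of $E$. A cube has \emph{level} $k\in\Z$ if $2^k<\sigma(Q)\leq2^{k+1}$. Two disjoint cubes of level $k$ cannot lie in a third cube of level $k$. Hence nestedness is an equivalence relation on the cubes of a given level.

\begin{definition}
The equivalence classes are called \emph{chains}. The \emph{weight} of a chain $\cf$ is
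\[
\omega(\cf)=\sum_{Q\in\cf}\sigma(Q).
\]
A chain is \emph{long} if it contains at least two cubes.
\end{definition}

A chain is a finite decreasing sequence of cubes from consecutive generations. Cubes from different chains of the same level are disjoint.

In the next two theorems, $P$ is coercive, $\gamma>0$, and \eqref{D} holds. Constants $c,C$, and those implicit in $\asymp$, do not depend on $f$ unless the context fixes $f$.

\begin{theorem}\label{order}
The operator $T_f$ belongs to $\Lc_{p,\infty}$ if and only if the right-hand side below is finite, and
\[
\|T_f\|_{p,\infty}^p\asymp
\begin{cases}
\|f\|_p^p,&p>2,\\[2pt]
\sup_{\lambda>0}\lambda\,\#\{\cf:\omega(\cf)>\lambda\},&p=2,\\[2pt]
\sup_{\lambda>0}\lambda^{p/2}\,\#\{Q:b(Q)>\lambda\},&p<2.
\end{cases}
\]
\end{theorem}

\begin{theorem}\label{main}
The operator $T_f$ is compact and satisfies \eqref{weyl} if and only if the following holds.
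\begin{enumerate}[{\rm(i)}]
\item For $p>2$: $f\in L_p(G)$.
\item For $p=2$: $f\in L_2(G)$ and
\[
\lim_{\lambda\to0}\lambda\,\#\{\text{long chains }\cf:\omega(\cf)>\lambda\}=0.
\]
\item For $p<2$:
\[
\lim_{R\to\infty}\limsup_{\lambda\to0}\lambda^{p/2}\,\#\{Q:Q\cap B(e,R)=\varnothing,\ b(Q)>\lambda\}=0.
\]
\end{enumerate}
\end{theorem}

In particular, the conditions do not depend on the dyadic system. The case $p>2$ rests on the known Cwikel estimate, and the main work is for $p=2$.

The following consequence answers the question in \cite{LMSZ}, and also reaches the endpoint $q=2$ for $p<2$. We use the Luxemburg norm on $L\log L$ associated with $t\log(e+t)$.

\begin{corollary}\label{orlicz}
Under the same hypotheses,
\[
\|T_f\|_{2,\infty}^2\leq C\sum_{Q\in\Dc_0}\big\||f|^2\big\|_{L\log L(Q)}\quad(p=2),\qquad
\|T_f\|_{p,\infty}^p\leq C\sum_{Q\in\Dc_0}\|f\|_{L_2(Q)}^p\quad(p<2).
\]
Formula \eqref{weyl} holds whenever the relevant sum is finite.
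\end{corollary}

There is also a version for weights of either sign. Write $x_\pm=\frac12(|x|\pm x)$.

\begin{theorem}\label{signed}
Let $P$ be coercive, $\gamma>0$, $V$ real, $f=|V|^{1/2}$ and $K_V=T_f^*M_{\operatorname{sgn}V}T_f$. Suppose either that $V$ is bounded with compact support, or that \eqref{D} and the condition in Theorem \ref{main} hold. Then
\[
\lim_{k\to\infty}k^{2/p}\mu(k,(K_V)_\pm)=\Big(\int_GV_\pm^{p/2}\,w\Big)^{2/p}.
\]
\end{theorem}

The first alternative does not require \eqref{D}. It extends the main theorem of \cite{LMSZ} to measurable coefficients for every $\gamma$. We do not treat unbounded weights when \eqref{D} fails.

Next we return to the plane. The function $N(\alpha)$ is defined variationally, using test functions in $C_c^\infty(\R^2)$. Integrability of $V$ is necessary for $N(\alpha)=O(\alpha)$, by \eqref{lower} below.

\begin{corollary}\label{plane}
Let $0\leq V\in L_1(\R^2)$. Define $V_1(x)=V(x)$ and $V_2(x)=|x|^{-4}V(x/|x|^2)$ for $|x|<1$, and extend both by zero. Let $\omega_1,\omega_2,\dots$ be the weights of all long chains of $V_1^{1/2}$ and $V_2^{1/2}$ in non-increasing order, followed by zeros if there are finitely many. Then
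\[
N(\alpha)=O(\alpha)\iff\omega_k=O(1/k),\qquad
\lim_{\alpha\to\infty}\frac{N(\alpha)}\alpha=\frac1{4\pi}\int V\iff\omega_k=o(1/k).
\]
Both conditions on $\omega_k$ include the requirement that such an ordering exists.
\end{corollary}

The last result is a counterpart, for $1+P$, of Frank's semiclassical Weyl law on $\R^d$ \cite{Fr}. As in that result, the positive part of the potential need only be locally integrable.

\begin{theorem}\label{schr}
Let $P$ be coercive and let $V\in L_{1,\rm loc}(G)$ be real. Suppose that $f=V_-^{1/2}$ satisfies the condition in Theorem \ref{main} with $\gamma=m/2$. Let $N_h$ be the largest dimension of a subspace of $C_c^\infty(G)$ on which the form of $h^m(1+P)+M_V$ is negative definite. Then
\[
\lim_{h\to0}h^dN_h=\int_GV_-^{d/m}\,w.
\]
\end{theorem}

\subsection{Examples}
The following construction imitates the radial examples of \cite{BL}.

\begin{example}\rm
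Let $p=2$, and choose nested cubes $Q_j\in\Dc_j$. Given positive integers $r_k$, $k\geq1$, put $j_1=0$ and $j_{k+1}=j_k+r_k$. Let $|f|^2$ be constant with total mass $2^{-k-1}$ on each $Q_{j_{k+1}-1}\setminus Q_{j_{k+1}}$, and zero elsewhere. Then $\{Q_j:j_k\leq j<j_{k+1}\}$ is a chain of weight $2^{-k}r_k$, and no other chain is long. Also, $|f|^2\in L\log L$ if and only if $\sum2^{-k}r_k<\infty$.

For $r_k=\lceil2^k/(k\log(k+1))\rceil$, formula \eqref{weyl} therefore holds although $|f|^2\notin L\log L$. For $r_k=\lceil2^k/k\rceil$, we have $T_f\in\Lc_{2,\infty}$, but \eqref{weyl} fails.
\end{example}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{sec-G} collects facts on graded groups and describes the rescaling of $P$.
\item Section \ref{sec-ideals} proves a converse to the perturbation lemma of Birman and Solomyak.
\item Section \ref{sec-bounded} treats bounded weights by rescaling at Lebesgue points. Rescaling is a standard tool for smooth coefficients \cite{Me,CHT}. Euclidean operators with non-smooth coefficients were treated by another method in \cite{BS72}.
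\item Section \ref{sec-cwikel} proves Theorem \ref{order}. Dyadic eigenvalue bounds and Schatten class criteria go back to \cite{KS,Lu,RS}, and Lemma \ref{transfer} adapts the expansions of Rochberg and Semmes \cite{RS}. The resulting model is a Hardy operator on a tree, as in \cite{ARS,EHL}. The lower bound uses logarithmic test functions, as in \cite{BL,GNY}.
\item Section \ref{sec-proof} proves the remaining results.
\end{itemize}

\section{Analysis on graded Lie groups}\label{sec-G}

\subsection{Sobolev spaces and the trace}
We use the following facts from \cite[Chapter 4]{FR}; see also \cite[Section 2]{LMSZ}. The spaces $W^t$ form a complex interpolation scale, $W^{-t}$ is dual to $W^t$, and $C_c^\infty(G)$ is dense in each. The map $X^\alpha:W^t\to W^{t-\len\alpha}$ is bounded. For $t\in2v\mathbb N$, the norm of $W^t$ is equivalent to $\sum_{\len\alpha\leq t}\|X^\alpha u\|_2$. Multiplication by $a\in C_b^\infty$ is bounded on $W^t$, with norm controlled by finitely many seminorms of $a$. In particular, $\pf$ is bounded on $W^s$.

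The algebra ${\rm VN}(G)$ consists of the bounded operators commuting with right translations. For $T\in{\rm VN}(G)$,
\begin{equation}\label{HS}
\|M_fT\|_2^2=\|f\|_2^2\,\tau(T^*T).
\end{equation}
If $H\geq0$ is affiliated with ${\rm VN}(G)$ and homogeneous of degree $r$, then
\begin{equation}\label{hom}
\tau(1_{[0,t]}(H))=t^{d/r}\tau(1_{[0,1]}(H)).
\end{equation}
For $H=\Lambda$ this quantity is finite and positive; see \cite[Section 3.3 and Appendix A]{LMSZ}.

Let $\phi\in C_c^\infty(G)$. It follows that $M_\phi J^{-2d}\in\Lc_2$, and that $M_\phi J^{-t}$ is compact for $t>0$. Interpolating between $M_\phi J^{-2d}$ and the bounded operators $J^tM_\phi J^{-t}$ gives
\begin{equation}\label{gain}
M_\phi\in\Lc_{4d}(W^{t+1},W^t),\qquad t\in\R.
\end{equation}

\subsection{Rescaling}
For $g\in G$ and $0<h\leq1$, define a unitary operator by $U_{g,h}u(y)=h^{d/2}u(\delta_h(y)g)$. Write
\[
T^{g,h}=U_{g,h}TU_{g,h}^*,\qquad P_{g,h}=h^mP^{g,h}.
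\]
We write $1_E$ also for multiplication by the indicator of $E$, so that $(1_{B(g,h)})^{g,h}=1_B$. Since $\int1_{B(g,h)}(x)\,dg=h^d|B|$, every positive or trace class operator $T$ satisfies
\begin{equation}\label{average}
h^d\Tr T=\frac1{|B|}\int_G\Tr(1_BT^{g,h}1_B)\,dg.
\end{equation}

\begin{lemma}\label{rescale}
The operators $P_{g,h}:W^s\to W^{-s}$ and $(1+P_{g,h})^{-1}:W^{-s}\to W^s$ are bounded uniformly in $g$ and $h$. For almost every $g$, they converge strongly as $h\to0$ to $\Pt$ and $(1+\Pt)^{-1}$. Moreover, for such $g$,
\[
c\Lambda^m\leq\Pt\leq C\Lambda^m,\qquad\tau(1_{[0,t]}(\Pt))=t^{d/m}w(g),\qquad c\leq w(g)\leq C.
\]
\end{lemma}

\begin{proof}
Rescaling the form inequalities for $P$ gives
\[
c\Lambda^m\leq h^m+P_{g,h}\leq C(h^m+\Lambda^m),
\]
and hence the uniform bounds. The coefficients of $P_{g,h}$ are $h^{m-\len\alpha-\len\beta}a_{\alpha\beta}(\delta_h(y)g)$. Let $g$ be a Lebesgue point of all the $a_{\alpha\beta}$. Then these coefficients converge to those of $\Pt$ boundedly and locally in measure. The smooth ones converge locally uniformly with all derivatives. Thus $P_{g,h}u\to\Pt u$ in $W^{-s}$ for $u\in C_c^\infty$, and so for $u\in W^s$. The inequalities for $\Pt$ follow in the limit, and the resolvent identity gives the convergence of the inverses.

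If $H_1\geq cH_2\geq0$ as forms, the ranges of $1_{[0,t]}(H_1)$ and $1_{(t/c,\infty)}(H_2)$ intersect trivially. For affiliated operators, this gives $\tau(1_{[0,t]}(H_1))\leq\tau(1_{[0,t/c]}(H_2))$. So $\tau(1_{[0,1]}(\Pt))$ is bounded above and below. By \eqref{hom}, it equals $w(g)$.
\end{proof}

\section{Trace ideals}\label{sec-ideals}

\subsection{Counting functions}
For a closed operator $T$, let $n(\lambda,T)$ be the rank of $1_{(\lambda,\infty)}(|T|)$. For self-adjoint $T$, put $n_\pm(\lambda,T)=n(\lambda,T_\pm)$. We write
\[
\|T\|_{q,\infty}^q=\sup_{\lambda>0}\lambda^qn(\lambda,T),\qquad D_q(T)=\limsup_{\lambda\to0}\lambda^qn(\lambda,T).
\]
The same notation applies to families of non-negative numbers, viewed as diagonal operators. The relation $\lambda^qn(\lambda,T)\to\kappa$ is equivalent to $k^{1/q}\mu(k,T)\to\kappa^{1/q}$. We often use $n(\lambda,T)\leq\lambda^{-q}\|T\|_q^q$ and Ky Fan's inequality
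\[
n\Big(\sum\lambda_i,\sum T_i\Big)\leq\sum n(\lambda_i,T_i).
\]

\subsection{Auxiliary lemmas}

\begin{lemma}\label{sum}
Let $0\leq q_0<q<q_1$, let $y\in\ell_{q,\infty}$ be non-negative, and put
\[
\Theta(\lambda)=\sum_{y_i>0}\min\{(y_i/\lambda)^{q_0},(y_i/\lambda)^{q_1}\}.
\]
Then $\sup\lambda^q\Theta(\lambda)\leq C\|y\|_{q,\infty}^q$ and $\limsup_{\lambda\to0}\lambda^q\Theta(\lambda)\leq CD_q(y)$.
\end{lemma}

\begin{proof}
Write $\Theta(\lambda)=\int_0^\infty n(t\lambda,y)\,d\min\{t^{q_0},t^{q_1}\}$ and use dominated convergence.
\end{proof}

The ``if'' part of the next lemma is due to Birman and Solomyak \cite{BS80}. The converse is what allows us to obtain necessary conditions.

\begin{lemma}\label{converse}
Let $T=T_l+S_l$ for $l\geq1$, where $T_l$ and $S_l$ are bounded and positive. Suppose that $\lambda^qn(\lambda,T_l)\to\kappa_l$ as $\lambda\to0$, and that $\kappa_l\to\kappa<\infty$. Then $\lambda^qn(\lambda,T)\to\kappa$ if and only if $D_q(S_l)\to0$.
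\end{lemma}

\begin{proof}
The ``if'' part follows from
\[
n(\lambda,T_l)\leq n(\lambda,T)\leq n((1-\eta)\lambda,T_l)+n(\eta\lambda,S_l).
\]
For the converse, fix positive integers $k$ and $L$. Compress all three operators to the orthogonal complement of the first $k$ eigenvectors of $T$, and mark the compressions by primes. Then $\mu(j,T')=\mu(j+k,T)$, while $\mu(j,T_l')\geq\mu(j+k,T_l)$ and $\mu(j,S_l')\geq\mu(j+k,S_l)$.

Take the trace of $T'=T_l'+S_l'$ over the span of the first $Lk$ eigenvectors of $T_l'$ and the first $k$ eigenvectors of $S_l'$. This gives
\[
\sum_{j=k}^{(L+2)k-1}\mu(j,T)\geq\sum_{j=k}^{(L+1)k-1}\mu(j,T_l)+k\mu(2k,S_l).
\]
Consequently,
\[
\limsup_{k\to\infty}k^{1/q}\mu(2k,S_l)\leq L(\kappa^{1/q}-\kappa_l^{1/q})+(\kappa/L)^{1/q}.
\]
Let $l\to\infty$, and then $L\to\infty$.
\end{proof}

\section{Asymptotics for bounded weights}\label{sec-bounded}

Condition \eqref{D} is not assumed in this section.

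\begin{lemma}\label{local}
Let $F$ be a bounded Borel function with compact support in $[0,\infty)$. For every $q>0$,
\[
\sup_{g,h}\|1_BF(P_{g,h})\|_q<\infty.
\]
If $F$ is continuous, then $1_BF(P_{g,h})\to1_BF(\Pt)$ in trace norm for almost every $g$.
\end{lemma}

\begin{proof}
Write $H=P_{g,h}$ and $R=(1+H)^{-1}$. All bounds below are uniform in $g$ and $h$. Let $\phi,\psi\in C_c^\infty$ be real, with $\psi=1$ near the support of $\phi$. The commutator $[H,M_\phi]$ is given by the form
\[
\sum\langle a\,[X^\beta,M_\phi]u,X^\alpha u'\rangle-\sum\langle a\,X^\beta u,[X^\alpha,M_\phi]u'\rangle,
\]
where $a$ denotes the rescaled coefficients. The first sum is bounded from $W^{s-1}$ to $W^{-s}$, and the second from $W^s$ to $W^{1-s}$. Both are unchanged on multiplication by $M_\psi$ on either side. By \eqref{gain}, $R[H,M_\phi]$ and $RM_\phi$ are therefore bounded in $\Lc_{4d}(W^s,W^s)$. Now
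\[
M_\phi F(H)=RM_\phi\cdot M_\psi(1+H)F(H)+R[H,M_\phi]\cdot M_\psi F(H).
\]
The second factors have the same form as the left-hand side, and are bounded from $L_2$ to $W^s$. Iterating $r$ times bounds $M_\phi F(H)$ in $\Lc_{4d/r}(L_2,W^s)$. This proves the first assertion.

For continuous $F$, Lemma \ref{rescale} gives $F(P_{g,h})\to F(\Pt)$ strongly. The operators $J^sF(P_{g,h})$ are uniformly bounded, and their adjoints converge strongly. As $1_BJ^{-s}$ is compact, $1_BF(P_{g,h})$ converges in operator norm. The inequality $\|T\|_1^2\leq\|T\|_\infty\|T\|_{1/2}$ completes the proof.
\end{proof}

\begin{lemma}\label{moments}
Let $V$ be real and bounded with compact support, let $F\in C_c([0,\infty))$ be real, and let $t>0$. Put $K_h=F(h^mP)M_VF(h^mP)$ and $k_g=V(g)F(\Pt)^2$. As $h\to0$, every limit point of $h^dn_+(t,K_h)$ lies between
\[
\int_G\tau(1_{(t,\infty)}(k_g))\,dg\qquad\text{and}\qquad\int_G\tau(1_{[t,\infty)}(k_g))\,dg.
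\]
\end{lemma}

\begin{proof}
By Lemma \ref{local}, $S_h=M_VF(h^mP)^2$ is trace class, and $\Tr K_h^r=\Tr S_h^r$ for integers $r\geq1$. For almost every $g$, we have $S_h^{g,h}\to k_g$ strongly and $1_BS_h^{g,h}\to1_Bk_g$ in trace norm. Hence, by \eqref{HS},
\[
\Tr(1_B(S_h^{g,h})^r)\to|B|\,\tau(k_g^r).
\]
These traces are uniformly bounded, and vanish for $g$ outside a fixed compact set. So \eqref{average} gives $h^d\Tr K_h^r\to\int\tau(k_g^r)\,dg$.

The $K_h$ are uniformly bounded. By the Weierstrass theorem, $h^d\Tr\Phi(K_h)\to\int\tau(\Phi(k_g))\,dg$ whenever $\Phi(x)/x^2$ is continuous. Approximate the two indicator functions by such $\Phi$.
\end{proof}

\begin{proposition}\label{bounded}
Theorem \ref{signed} holds for bounded $V$ with compact support.
\end{proposition}

\begin{proof}
It suffices to treat the plus sign. For $0<\epsilon<1$, put
\[
F_\epsilon(x)=\big(\max\{x,\epsilon\}^{-\gamma/m}-\epsilon\big)_+,\qquad
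Y=h^{-\gamma}T_f-M_fF_\epsilon(h^mP).
\]
We first show that, for every $t>0$,
\begin{equation}\label{error}
\lim_{\epsilon\to0}\limsup_{h\to0}h^dn(t,Y)=0.
\end{equation}
The operator $Y1_{(\epsilon,\infty)}(h^mP)$ has norm at most $\|f\|_\infty(\epsilon+o(1))$ as $h\to0$. For the other part, fix $q<\min\{1,p\}$. Cover the support of $f$ by $O(2^{jd})$ balls of radius $2^{-j}$. Lemma \ref{local} and the $q$-triangle inequality give
\[
\|M_f1_{[0,2^{jm}]}(P)\|_q^q\leq C2^{jd},\qquad j\geq0.
\]
Let $h^m\leq\epsilon$. On $[0,\epsilon]$ we have $F_\epsilon(x)\leq C(h^m+x)^{-\gamma/m}$. Decomposing the spectrum dyadically, we obtain
\[
\|Y1_{[0,\epsilon]}(h^mP)\|_q^q\leq C\sum_{1\leq2^j\leq2\epsilon^{1/m}/h}(2^jh)^{-\gamma q}2^{jd}\leq Ch^{-d}\epsilon^{(d-\gamma q)/m}.
\]
This proves \eqref{error}.

For $0<\eta<1$, the Cauchy--Schwarz inequality places $h^{-2\gamma}K_V$ between the two operators
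\[
F_\epsilon(h^mP)M_{V\pm\eta|V|}F_\epsilon(h^mP)\pm(1+\eta^{-1})Y^*Y.
\]
Apply Lemma \ref{moments} to the first term at the thresholds $1\mp\eta$, and apply \eqref{error} to the second. As $\epsilon\downarrow0$, we have $F_\epsilon(x)\uparrow x^{-\gamma/m}$. By Lemma \ref{rescale},
\[
\tau\big(1_{(t,\infty)}(y(\Pt)^{-2\gamma/m})\big)=(y_+/t)^{p/2}w(g),\qquad y\in\R,
\]
and the same holds for $[t,\infty)$. Letting $\epsilon\to0$ and then $\eta\to0$ gives
\[
h^dn_+(h^{2\gamma},K_V)\to\int_GV_+^{p/2}\,w.\qedhere
\]
\end{proof}

Taking $V=|f|^2$ gives \eqref{weyl} for bounded $f$ with compact support. The counting function of $T_f$ increases with $|f|$. Truncation therefore shows that, for every $f$,
\begin{equation}\label{lower}
\liminf_{\lambda\to0}\lambda^pn(\lambda,T_f)\geq\int_G|f|^pw\geq c\|f\|_p^p.
\end{equation}

\section{Cwikel-type estimates}\label{sec-cwikel}

We now assume \eqref{D}. Up to an isomorphism independent of $f$, the operator $T_f$ is then $M_f:W^\gamma\to L_2$. For $p>2$, the estimate
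\begin{equation}\label{cwikel}
\|T_f\|_{p,\infty}\leq C\|f\|_p
\end{equation}
is known; see \cite[Theorem 3.3]{MSZ} and \cite[Appendix B]{LMSZ}. Together with \eqref{lower}, it proves that case of Theorem \ref{order}. The other cases are contained in the following proposition, which occupies the rest of this section.

\begin{proposition}\label{twosided}
Let $y=\omega$ if $p=2$, and $y=b$ if $p<2$. Then $T_f\in\Lc_{p,\infty}$ if and only if $y\in\ell_{p/2,\infty}$. In that case,
\[
\|T_f\|_{p,\infty}^2\asymp\|y\|_{p/2,\infty},\qquad D_p(T_f)\asymp D_{p/2}(y).
\]
\end{proposition}

Fix $\phi\in C_c^\infty(B(e,2C_0))$ with $0\leq\phi\leq1$ and $\phi=1$ on $B(e,C_0)$. Put
\[
\pi_Q(x)=\delta_{1/\ell(Q)}(xz_Q^{-1}),\qquad\phi_Q=\phi\circ\pi_Q.
\]
Thus $\phi_Q=1$ on $Q$, and the supports of the $\phi_Q$ in one generation have bounded overlap.

\subsection{Reduction to a tree}
In exponential coordinates, the support of $\phi$ lies in the interior of a Euclidean cube. Let $e_\nu$, $\nu\in\Z^{\dim G}$, be the Fourier exponentials of this cube. Put $\langle\nu\rangle=1+|\nu|$ and $e_{\nu,Q}=1_Q\cdot e_\nu\circ\pi_Q$. On bounded sets, the Euclidean distance is at most a multiple of $\rho$. Hence
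\begin{equation}\label{lip}
|e_{\nu,Q}|=1_Q,\qquad|e_{\nu,Q}(x)-e_{\nu,Q}(x')|\leq C\langle\nu\rangle\frac{\rho(x,x')}{\ell(Q)},\quad x,x'\in Q.
\end{equation}
Define $A_\nu:\ell_2(\Dc)\to L_2(G)$, initially on finitely supported sequences, by
\[
A_\nu t=f\sum_Q\ell(Q)^{\gamma-d/2}\,t_Q\,e_{\nu,Q}.
\]

\begin{lemma}\label{transfer}
Suppose that $n(\sqrt\lambda,A_\nu)\leq\langle\nu\rangle^2\Theta(\lambda)$ for all $\nu$ and $\lambda$, where $\lambda^{p/2}\Theta(\lambda)$ is bounded. Then $T_f$ is bounded, and
\[
\|T_f\|_{p,\infty}^p\leq C\sup_{\lambda>0}\lambda^{p/2}\Theta(\lambda),\qquad
D_p(T_f)\leq C\limsup_{\lambda\to0}\lambda^{p/2}\Theta(\lambda).
\]
\end{lemma}

\begin{proof}
For $u\in W^\gamma$ and $j\geq0$, put $u_j=1_{[\theta^{-j},\theta^{-j-1})}(J)u$. Then
\[
\sum_j\theta^{-2j\gamma}\|u_j\|_2^2\leq\|u\|_{W^\gamma}^2,\qquad\|X^\alpha u_j\|_2\leq C_\alpha\theta^{-j\len\alpha}\|u_j\|_2.
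\]
For $Q\in\Dc_j$, expand $\phi\cdot(u_j\circ\pi_Q^{-1})=\sum_\nu\widehat u_Q(\nu)e_\nu$. Euclidean derivatives are combinations of the $X^\alpha$ with polynomial coefficients. So for every $N$ there is $N'$ such that
\[
\sum_\nu\langle\nu\rangle^{2N}|\widehat u_Q(\nu)|^2\leq C\sum_{\len\alpha\leq N'}\theta^{j(2\len\alpha-d)}\int_{\operatorname{supp}\phi_Q}|X^\alpha u_j|^2.
\]
Put $(t_\nu u)_Q=\langle\nu\rangle^N\ell(Q)^{d/2-\gamma}\widehat u_Q(\nu)$. Summing over $Q$ and $j$ shows that the maps $t_\nu:W^\gamma\to\ell_2(\Dc)$ are uniformly bounded. If only finitely many $u_j$ are non-zero, then pointwise
\[
fu=\sum_\nu\langle\nu\rangle^{-N}A_\nu t_\nu u.
\]

Choose $N=M+\dim G+1$, where $Mp>\dim G+2$. The hypothesis implies $\|A_\nu\|_\infty=O(\langle\nu\rangle^{2/p})$. The series therefore converges in operator norm, and by density it represents $M_f$ on $W^\gamma$. Ky Fan's inequality gives
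\[
n(C\sqrt\lambda,T_f)\leq\sum_\nu\langle\nu\rangle^2\,\Theta(\langle\nu\rangle^{2M}\lambda).
\]
Both conclusions follow, the second by dominated convergence.
\end{proof}

\subsection{Upper bounds}
Let $p<2$. The cubes with $b(Q)>\lambda$ contribute rank at most $n(\lambda,b)$ to $A_\nu$. The others contribute an operator whose squared Hilbert--Schmidt norm is the sum of their $b(Q)$. Hence
\[
n(\sqrt\lambda,A_\nu)\leq\sum_Q\min\{1,b(Q)/\lambda\}.
\]
Lemmas \ref{sum} and \ref{transfer} give the upper bounds in Proposition \ref{twosided} for $p<2$. For $p=2$, they follow in the same way from the next lemma.

\begin{lemma}\label{chains}
Let $p=2$, let $\Sc$ be a set of chains, and let $A_\nu^\Sc$ be the restriction of $A_\nu$ to sequences supported on their cubes. Then
\[
n(\sqrt\lambda,A_\nu^\Sc)\leq C\langle\nu\rangle^2\sum_{\cf\in\Sc}\min\big\{(\omega(\cf)/\lambda)^{1/2},(\omega(\cf)/\lambda)^2\big\}.
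\]
\end{lemma}

\begin{proof}
We drop the index $\nu$ from $A_\nu^\Sc$ and $e_{\nu,Q}$.

{\bf Step 1.} We claim that, for any set $\Sc$ of chains,
\begin{equation}\label{four}
\|A^\Sc\|_4^4\leq C\sum_{\cf\in\Sc}\omega(\cf)^2.
\end{equation}
The left-hand side is $\sum|\langle fe_Q,fe_{Q'}\rangle|^2\leq2\sum_{Q'\subset Q}\sigma(Q')^2$. Suppose that a cube of $\cf'$ lies in a cube of $\cf$. Let their levels be $k-j$ and $k$, so that $j\geq0$. This pair of chains contributes at most
\[
C\,\#\cf\,\#\cf'\,4^{k-j}\leq C2^{-j}\omega(\cf)\omega(\cf')\leq C\big(2^{-3j/2}\omega(\cf)^2+2^{-j/2}\omega(\cf')^2\big).
\]
Given $\cf'$ and $j$, there is at most one such $\cf$. Given $\cf$ and $j$, there are at most $2^{j+1}$ such $\cf'$, since they lie disjointly in the largest cube of $\cf$. Summing proves \eqref{four}.

{\bf Step 2.} Let $\cf$ consist of $Q_1\supset\dots\supset Q_L$. We claim that for every integer $r\geq1$ there is an operator $F$ of rank at most $r$ with
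\begin{equation}\label{single}
\|A^{\{\cf\}}-F\|_2^2\leq C\langle\nu\rangle^2\omega(\cf)/r.
\end{equation}
This is trivial for $r\geq L$, so let $r<L$. Note that $L\sigma(Q_1)\leq2\omega(\cf)$. Fix $z\in Q_L$ and put $Q_{L+1}=\varnothing$. By \eqref{lip},
\[
\sum_i\|fe_{Q_i}-e_{Q_i}(z)f1_{Q_i}\|_2^2\leq C\langle\nu\rangle^2\sum_{i\leq i'}\theta^{2(i'-i)}\sigma(Q_{i'}\setminus Q_{i'+1})\leq C\langle\nu\rangle^2\sigma(Q_1).
\]
This is within the bound in \eqref{single}.

Now divide $(0,\sigma(Q_1)]$ into $r$ equal intervals. Let $\widetilde Q_i$ be the smallest cube of $\cf$ whose mass lies in the same interval as $\sigma(Q_i)$. There are at most $r$ distinct cubes $\widetilde Q_i$, and
\[
\sum_i\|f1_{Q_i}-f1_{\widetilde Q_i}\|_2^2\leq L\sigma(Q_1)/r\leq2\omega(\cf)/r.
\]
The operator with columns $e_{Q_i}(z)f1_{\widetilde Q_i}$ satisfies \eqref{single}.

{\bf Step 3.} Apply \eqref{four} to the chains with $\omega(\cf)\leq\lambda$. To each remaining chain apply \eqref{single} with $r_\cf=\lceil(\omega(\cf)/\lambda)^{1/2}\rceil$. Different chains act on orthogonal subspaces of $\ell_2(\Dc)$, so the squared Hilbert--Schmidt errors add. These chains therefore contribute an operator of rank at most $\sum r_\cf$, and an error of squared Hilbert--Schmidt norm at most $C\langle\nu\rangle^2\lambda\sum r_\cf$. Ky Fan's inequality finishes the proof.
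\end{proof}

\subsection{Lower bounds}
Assume that $T_f\in\Lc_{p,\infty}$. We shall use the $\phi_Q$ as test functions.

\begin{lemma}\label{bessel}
For finitely supported $t$,
\[
\Big\|\sum_Q\ell(Q)^{\gamma-d/2}t_Q\phi_Q\Big\|_{W^\gamma}^2\leq C\sum_Q|t_Q|^2.
\]
\end{lemma}

\begin{proof}
Let $u_j$ be the part of the sum over $\Dc_j$, and let $y_j^2=\sum_{Q\in\Dc_j}|t_Q|^2$. Scaling and bounded overlap give $\|u_j\|_{W^r}\leq C_r\theta^{j(\gamma-r)}y_j$ for $r=0,2v,4v,\dots$. By interpolation, this holds for all $r\geq0$. For $i\leq j$, we obtain
\[
|\langle u_i,u_j\rangle_{W^\gamma}|\leq\|u_i\|_{W^{2\gamma}}\|u_j\|_2\leq C\theta^{(j-i)\gamma}y_iy_j.
\]
Sum over $i$ and $j$.
\end{proof}

The support of $\phi_Q$ may meet neighbouring cubes of much greater mass. To deal with this, we pass to cubes that have no such neighbours. For $Q,Q'\in\Dc_j$, put $\varrho(Q,Q')=\theta^{-j}\rho(z_Q,z_{Q'})$. There are at most $C(1+r)^d$ cubes $Q'$ with $\varrho(Q,Q')\leq r$. Call a cube $Q$ of positive mass \emph{dominant} if $\sigma(Q')\leq2^{\varrho(Q,Q')}\sigma(Q)$ for all $Q'$ in its generation. A dominant cube satisfies
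\begin{equation}\label{dominant}
\sigma(B(z_Q,r\ell(Q)))\leq C3^r\sigma(Q),\qquad r>0.
\end{equation}

Testing $T_f$ on $\phi_Q$ for $Q\in\Dc_0$ shows that the masses of cubes are bounded. So for every $Q$ of positive mass, we can choose $Q^\sharp$ in the same generation that maximizes $2^{-\varrho(Q,Q^\sharp)}\sigma(Q^\sharp)$. By the triangle inequality, $Q^\sharp$ is dominant. Also,
\begin{equation}\label{sharp}
2^{\varrho(Q,Q^\sharp)}\leq\sigma(Q^\sharp)/\sigma(Q).
\end{equation}

\begin{proof}[Proof of the lower bounds in Proposition \ref{twosided} for $p<2$]
Put $\vartheta=\theta^{d-2\gamma}>1$. Passing to the parent multiplies $b$ by at least $\vartheta$. Hence the cubes with $\lambda<b(Q)\leq\vartheta\lambda$ are disjoint. Let $\Sc$ be a finite set of dominant cubes of this kind.

If $Q,Q'\in\Sc$ and $\ell(Q')\leq\ell(Q)$, then $\sigma(Q')\geq\sigma(Q)/\vartheta$. If also the supports of $\phi_Q$ and $\phi_{Q'}$ meet, then $Q'\subset B(z_Q,5C_0\ell(Q))$. By \eqref{dominant}, there are at most $C$ such $Q'$ for each $Q$. Selecting greedily from the largest cube down, we find at least $c\,\#\Sc$ functions $\phi_Q$ with disjoint supports. On their span, Lemma \ref{bessel} gives $\|fu\|_2^2\geq c\lambda\|u\|_{W^\gamma}^2$. Thus $\#\Sc\leq Cn(c\sqrt\lambda,T_f)$.

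If $b(Q)>\lambda$, then $\vartheta^i\lambda<b(Q^\sharp)\leq\vartheta^{i+1}\lambda$ for some $i\geq0$. By \eqref{sharp}, $\varrho(Q,Q^\sharp)\leq C(1+i)$. Hence
\[
n(\lambda,b)\leq C\sum_{i\geq0}(1+i)^d\,n(c\vartheta^{i/2}\sqrt\lambda,T_f),
\]
which gives both lower bounds.
\end{proof}

Now let $p=2$. Let $\omega^\sharp(\cf)$ be the sum of the masses of the dominant cubes in $\cf$. There are at most $2^{-k}\|f\|_2^2$ chains of level $k$, so
\begin{equation}\label{heavy}
\#\{\text{chains of level }k\text{ with }2^{k+1}>\lambda\}\leq4\|f\|_2^2/\lambda.
\end{equation}

\begin{lemma}\label{gram}
We have $n(\lambda,\omega^\sharp)\leq Cn(c\sqrt\lambda,T_f)+4\|f\|_2^2/\lambda$.
\end{lemma}

\begin{proof}
By \eqref{heavy}, it suffices to bound the size of a finite set $\Sc$ of chains $\cf$ whose levels $k$ satisfy $2^{k+1}\leq\lambda<\omega^\sharp(\cf)$. In each such chain choose $r_\cf=\lceil2^{-k-1}\lambda\rceil$ dominant cubes. Then $\lambda/2\leq2^kr_\cf\leq\lambda$. Put $\Phi_\cf=r_\cf^{-1/2}\sum\phi_Q$, with the sum over the chosen cubes.

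We have $0\leq\Phi_\cf\leq r_\cf^{1/2}$, with equality on the right on the smallest chosen cube. If $Q$ is the largest chosen cube, then $\Phi_\cf$ is supported in $B_\cf=B(z_Q,3C_0\ell(Q))$. By \eqref{dominant}, $\sigma(B_\cf)\leq C2^k$.

The balls $B_\cf$ of a fixed level $k$ have bounded overlap. Indeed, among those containing a given point, let the largest have centre $z_Q$. The cubes defining the others are disjoint, have mass greater than $2^k$, and lie in $B(z_Q,7C_0\ell(Q))$. So \eqref{dominant} bounds their number.

Let $\Gamma$ be the Gram matrix of the functions $f\Phi_\cf$, $\cf\in\Sc$. Then $\Tr\Gamma\geq\frac\lambda2\#\Sc$. Writing $k'$ for the level of $\cf'$, we also have
\[
\|\Gamma\|_2^2\leq2\lambda^2\sum_{\cf'}\sum_{k\geq k'}2^{-k-k'}\sum_{\cf\text{ of level }k}\sigma(B_\cf\cap B_{\cf'})^2
\leq C\lambda^2\sum_{\cf'}\sum_{k\geq k'}2^{k'-k}\leq C\lambda^2\,\#\Sc.
\]
The eigenvalues of $\Gamma$ exceeding $\lambda/4$ have sum at least $\frac\lambda4\#\Sc$. By the Cauchy--Schwarz inequality, there are at least $c\,\#\Sc$ of them. Lemma \ref{bessel} gives $\|\sum t_\cf\Phi_\cf\|_{W^{d/2}}^2\leq C\sum|t_\cf|^2$, so $c\,\#\Sc\leq n(c\sqrt\lambda,T_f)$.
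\end{proof}

\begin{lemma}\label{charge}
We have
\[
n(2\lambda,\omega)\leq C\sum_\cf\min\big\{(\omega^\sharp(\cf)/\lambda)^{4/5},(\omega^\sharp(\cf)/\lambda)^{4/3}\big\}.
\]
\end{lemma}

\begin{proof}
Suppose that $\cf$ has level $k$ and $\cf'$ has level $k+i$, where $i\geq0$. Put
\[
M_i(\cf,\cf')=\frac1{\omega^\sharp(\cf')}\sum_{Q\in\cf,\ Q^\sharp\in\cf'}\sigma(Q).
\]
The entry is zero if the sum is empty, or if the levels do not differ by $i$. Then $\omega=\sum_{i\geq0}M_i\omega^\sharp$. By \eqref{sharp}, every pair in the sum has $\varrho(Q,Q^\sharp)\leq i+1$. Each dominant cube thus arises from at most $C(1+i)^d$ such cubes $Q$, and
\[
\sum_\cf M_i(\cf,\cf')\leq C(1+i)^d2^{-i}.
\]

We next count the non-zero entries. Fix $\cf'$, and let $Q'$ be its largest dominant cube. Every $\cf$ with a non-zero entry has a cube inside $B(z_{Q'},(i+C)\ell(Q'))$. These cubes are disjoint and have mass greater than $2^k$. By \eqref{dominant}, there are at most $C6^i$ of them.

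Now fix $\cf$. For each $\cf'$ with a non-zero entry, choose $Q\in\cf$ with $Q^\sharp\in\cf'$. Let $Q_0$ be the largest of the chosen $Q$. The cubes $Q^\sharp$ are disjoint, have mass greater than $2^{k+i}$, and lie in $B(z_{Q_0^\sharp},(2i+C)\ell(Q_0))$. By \eqref{dominant}, there are at most $C9^i$ of them.

H\"older's inequality, applied to columns for $q\leq1$ and to rows for $q\geq1$, now gives
\[
\|M_i\|_{\ell_q\to\ell_q}\leq C\,9^{i|1-1/q|}(1+i)^d2^{-i}.
\]
Since $9^{1/4}<2$, the matrix $\sum_iM_i$ is bounded on $\ell_{4/5}$ and on $\ell_{4/3}$. Apply the first bound to the terms of $\omega^\sharp$ exceeding $\lambda$, and the second to the rest.
\end{proof}

\begin{proof}[Proof of the lower bounds in Proposition \ref{twosided} for $p=2$]
By \eqref{lower}, $\|f\|_2^2\leq CD_2(T_f)$. Lemma \ref{gram} therefore gives $\|\omega^\sharp\|_{1,\infty}\leq C\|T_f\|_{2,\infty}^2$ and $D_1(\omega^\sharp)\leq CD_2(T_f)$. By Lemmas \ref{charge} and \ref{sum}, the same bounds hold for $\omega$.
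\end{proof}

This completes the proofs of Proposition \ref{twosided} and Theorem \ref{order}.

\section{Proof of the spectral asymptotic theorem}\label{sec-proof}

\subsection{Reduction to tails}
Put
\[
E_l=\{|f|>l\}\cup(G\setminus B(e,l)),\qquad f_l=f1_{E_l}.
\]

\begin{proposition}\label{tails}
Let $T_f\in\Lc_{p,\infty}$. Then \eqref{weyl} holds if and only if $D_p(T_{f_l})\to0$. The same is true for any decreasing sets $E_l$ such that $f_l\to0$ almost everywhere and each $f-f_l$ is bounded with compact support.
\end{proposition}

\begin{proof}
By \eqref{lower}, $f\in L_p(G)$. We have
\[
T_f^*T_f=T_{f-f_l}^*T_{f-f_l}+T_{f_l}^*T_{f_l}.
\]
Apply Proposition \ref{bounded} and Lemma \ref{converse} with $q=p/2$.
\end{proof}

\subsection{The non-critical cases}
Part (i) of Theorem \ref{main} follows from \eqref{cwikel} and Proposition \ref{tails}.

Let $p<2$ and $Q_0\in\Dc_0$. The number of cubes $Q\in\Dc_j$ with $Q\subset Q_0$ and $b(Q)>\lambda$ is at most
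\[
\min\{C\theta^{-jd},\ \theta^{j(2\gamma-d)}\sigma(Q_0)/\lambda\}.
\]
The sum over $j$ is at most $C(\sigma(Q_0)/\lambda)^{p/2}$. Theorem \ref{order} now gives
\begin{equation}\label{lpl2}
\|T_f\|_{p,\infty}^p\leq C\sum_{Q\in\Dc_0}\|f\|_{L_2(Q)}^p.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}{\rm(iii)}]
If \eqref{weyl} holds, then $D_p(T_{f_l})\to0$. A cube disjoint from $B(e,l)$ has the same mass for $f$ and for $f_l$. So the condition follows from Proposition \ref{twosided}.

Conversely, assume the condition. Let $\Omega$ be the union of the cubes in $\Dc_0$ that meet $B(e,R)$. By Proposition \ref{twosided}, for large $R$ the operator $T_{f1_{G\setminus\Omega}}$ lies in $\Lc_{p,\infty}$, and its $D_p$ tends to zero as $R\to\infty$. For fixed $R$, estimate \eqref{lpl2} gives $T_{f1_\Omega}\in\Lc_{p,\infty}$ and $\|T_{f_l1_\Omega}\|_{p,\infty}\to0$. Hence $T_f\in\Lc_{p,\infty}$ and $D_p(T_{f_l})\to0$.
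\end{proof}

\subsection{The critical case}
Write $Q_\cf$ for the largest cube of $\cf$, and $Q^\cf$ for the smallest. Let $\sigma_l$ and $\omega_l$ denote the mass and the chain weights of $f_l$.

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}, sufficiency]
By \eqref{heavy}, the weights of the one-cube chains belong to $\ell_{1,\infty}$. So $\omega\in\ell_{1,\infty}$ and $T_f\in\Lc_{2,\infty}$. The operator of Lemma \ref{transfer} for $f_l$ is $1_{E_l}A_\nu$. We split it according to the chains of $f$.

By Lemmas \ref{chains} and \ref{sum}, the long chains contribute at most $\langle\nu\rangle^2\Theta(\lambda)$ to the counting function at $\sqrt\lambda$. Here $\Theta$ is independent of $l$, and $\lambda\Theta(\lambda)$ is bounded and tends to zero as $\lambda\to0$.

Fix $K>0$. The one-cube chains with $2^k>K\lambda$ contribute rank at most $2\|f\|_2^2/(K\lambda)$. Those of a single level $k$ are disjoint. They contribute an operator with orthogonal columns, whose $\Lc_4$ norm is
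\[
\Big(\sum\sigma_l(Q)^2\Big)^{1/4}\leq(2^{k+1}\|f_l\|_2^2)^{1/4}.
\]
Summing these norms over $2^k\leq K\lambda$, we obtain
\[
n(2\sqrt\lambda,1_{E_l}A_\nu)\leq\langle\nu\rangle^2\Theta(\lambda)+C\lambda^{-1}\big(K^{-1}\|f\|_2^2+K\|f_l\|_2^2\big).
\]
Lemma \ref{transfer}, optimized over $K$, gives $D_2(T_{f_l})\leq C\|f\|_2\|f_l\|_2\to0$. Apply Proposition \ref{tails}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}, necessity]
Assume \eqref{weyl}. Then $f\in L_2(G)$, and Propositions \ref{tails} and \ref{twosided} give $D_1(\omega_l)\to0$. Fix $l$ and $L$. We divide the long chains of $f$ with $\omega(\cf)>\lambda$ into three classes. As before, $k$ denotes the level of $\cf$.

{\bf Class 1:} $\#\cf\leq L$. Let $Z_k$ be the union of the $Q_\cf$ over all long chains of level $k$. Let $x$ be a Lebesgue point of $|f|^2$ with $f(x)\neq0$. Children have at most a quarter of the volume of their parent. So every child of a small enough cube containing $x$ has less than half of its mass, and such a cube does not begin a long chain. Thus $x$ lies in only finitely many $Z_k$, and $\sigma(Z_k)\to0$ as $k\to-\infty$. The size of this class is at most
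\[
\sum_{2^{k+1}L>\lambda}2^{-k}\sigma(Z_k)=o(1/\lambda).
\]

{\bf Class 2:} $\#\cf>L$ and $\sigma_l(Q^\cf)>2^{k-1}$. Every cube of $\cf$ then has level $k$ or $k-1$ for $f_l$. These cubes lie in at most two chains of $f_l$, and one of the two has weight at least $\omega(\cf)/8$. Each chain of $f_l$ arises in this way from at most two chains of $f$. The size of this class is at most $2n(\lambda/8,\omega_l)$.

{\bf Class 3:} $\#\cf=r>L$ and $\sigma(Q^\cf\setminus E_l)>2^{k-1}$. Then $l^2|Q^\cf|>2^{k-1}$, so $|Q_\cf|\geq4^{r-1}2^{k-1}l^{-2}$. Also $Q_\cf\subset B(e,l+2C_0)$. For given $k$ and $r$, there are therefore at most $C_l2^{-k}4^{-r}$ such chains. Since $2^{k+1}r>\lambda$, the size of this class is at most $C_l\lambda^{-1}\sum_{r>L}r4^{-r}$.

These classes are exhaustive because $\sigma(Q^\cf)>2^k$. Multiply the three bounds by $\lambda$. Let $\lambda\to0$, then $L\to\infty$, and finally $l\to\infty$.
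\end{proof}

\begin{proof}[Proof of Theorem \ref{signed}]
The first alternative is Proposition \ref{bounded}. In the second,
\[
\pm(K_V-K_{V1_{G\setminus E_l}})\leq T_{f_l}^*T_{f_l},\qquad D_p(T_{f_l})\to0.
\]
So the formula passes from $V1_{G\setminus E_l}$ to $V$ by the min-max principle.
\end{proof}

\subsection{Orlicz weights}

\begin{proof}[Proof of Corollary \ref{orlicz}]
The estimate for $p<2$ is \eqref{lpl2}. Let $p=2$ and $V=|f|^2$. Put $\Xi(x)=\sup\{\#\cf:x\in Q^\cf\}$. The chains with $x\in Q^\cf$ have distinct levels. If such a chain has $\omega(\cf)>\lambda$, then $2^{-k}<2\Xi(x)/\lambda$. Hence
\[
n(\lambda,\omega)\leq\int\sum_{\cf:\ x\in Q^\cf,\ \omega(\cf)>\lambda}2^{-k}\,d\sigma(x)\leq\frac4\lambda\int V\,\Xi.
\]
Let $\Mc^+(x)$ and $\Mc^-(x)$ be the supremum and the infimum of $\sigma(Q)/|Q|$ over the cubes containing $x$. Comparing $Q^\cf$ with $Q_\cf$ gives $\Mc^+\geq\frac184^{\#\cf}\Mc^-$ on $Q^\cf$. So $\Xi\leq2+\log(\Mc^+/\Mc^-)$, and it remains to show that
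\[
\int_{Q_0}V\big(2+\log(\Mc^+/\Mc^-)\big)\leq C\|V\|_{L\log L(Q_0)},\qquad Q_0\in\Dc_0.
\]
Both sides are homogeneous in $V$, so we take the norm to be $1$. Considering the maximal cubes with average less than $t$ gives $\sigma(Q_0\cap\{\Mc^-<t\})\leq t|Q_0|$. Hence $\int_{Q_0}V\log_+(1/\Mc^-)\leq|Q_0|$. Also
\[
V\log_+\Mc^+\leq2V\log(e+V)+4(\Mc^+)^{3/4}.
\]
The last term has bounded integral over $Q_0$, by the weak type $(1,1)$ inequality for $\Mc^+$. This proves the estimate.

If the sum in the corollary is finite for $f$, then the sum for $f_l$ tends to zero. Proposition \ref{tails} gives \eqref{weyl}.
\end{proof}

\subsection{Schr\"odinger operators}

\begin{proof}[Proof of Corollary \ref{plane}]
Identify $\R^2\cup\{\infty\}$ with $\mathbb S^2$ by stereographic projection, which preserves the Dirichlet integral. Let $\widetilde V$ be the density of $V\,dx$ with respect to area. Consider the mean-zero functions in $W^1_2(\mathbb S^2)$ with the Dirichlet norm. Let $K(V)$ be the operator on this space defined by the closure of the form $\int V|u|^2dx$ on smooth functions. A point has zero capacity and $V$ is integrable, so
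\[
0\leq N(\alpha)-n(1/\alpha,K(V))\leq1.
\]

Put $S_i=M_{V_i^{1/2}}(1-\Delta)^{-1/2}$. Multiplication by a cutoff equal to $1$ on the unit disc is bounded in both directions between $W_2^1(\mathbb S^2)$ and $W_2^1(\R^2)$. Inversion is an isometry of the sphere exchanging the hemispheres. Thus
\[
\max_in(C\sqrt\lambda,S_i)-1\leq n(\lambda,K(V))\leq\sum_in(c\sqrt\lambda,S_i).
\]
Theorem \ref{order} and \eqref{heavy} give the first equivalence.

The same inequalities hold for the tails $V1_{\{\widetilde V>l\}}$. For bounded $\widetilde V$, the relation $\lambda n(\lambda,K(V))\to\frac1{4\pi}\int V$ is the classical weighted Weyl law on the sphere; see \cite{BS80}. By Lemma \ref{converse} and Proposition \ref{tails}, this relation holds for $V$ if and only if both $S_i$ satisfy \eqref{weyl}. Now apply Theorem \ref{main}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{schr}]
Dropping $V_+$ gives $N_h\leq n(h^{m/2},T_f)$, and the upper bound follows from Theorem \ref{main}.

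For the lower bound, monotonicity allows us to assume that $V$ is bounded below. Put $V_l=\min\{V,l\}$. Take a real $\psi\in C_c^\infty(G)$, and let $\chi=1_{[0,L]}$. The operator $Z_h=M_\psi\chi(h\Lambda)$ has range in $C_c^\infty(G)$. The forms
\[
H_h=-Z_h^*\big(h^m(1+P)+M_{V_l}\big)Z_h
\]
define uniformly bounded operators. For $\eta>0$, the min-max principle and \eqref{HS} give
\[
h^dN_h\geq h^dn_+(\eta,H_h)-C\eta^{-1}L^d\int\psi^2(V-l)_+.
\]
By Lemma \ref{rescale}, for almost every $g$ the operators $H_h^{g,h}$ converge strongly to
\[
H_g=-\psi(g)^2\chi(\Lambda)\big(\Pt+V_l(g)\big)\chi(\Lambda).
\]
Let $\Phi$ be continuous with $0\leq\Phi\leq1_{(\eta,\infty)}$. Apply \eqref{average} to $\Phi(H_h)$, and use Fatou's lemma for both the trace and the integral. This gives $\liminf h^dn_+(\eta,H_h)\geq\int\tau(\Phi(H_g))\,dg$. Restricting the integral and letting $l\to\infty$, we obtain
\[
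\liminf_{h\to0}h^dN_h\geq\int_{\{V<0,\ \psi=1\}}\tau\Big(\Phi\big(-\chi(\Lambda)(\Pt+V(g))\chi(\Lambda)\big)\Big)\,dg.
\]

As $L\to\infty$, the ranges of $\chi(\Lambda)$ become dense in $W^s$. By Galerkin approximation, $\chi(\Lambda)(\Pt+V(g))\chi(\Lambda)$ tends to $\Pt+V(g)$ in the strong resolvent sense. Fatou's lemma then allows us to remove $\chi(\Lambda)$ from the last inequality. Finally, let $\Phi\uparrow1_{(0,\infty)}$ and let $\{\psi=1\}$ exhaust $G$. By Lemma \ref{rescale}, the right-hand side tends to $\int V_-^{d/m}w$.
\end{proof}

\end{document}
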